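\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\,{\rm dvol}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title{Convergence to harmonic maps for Landau-Lifshitz flows into symmetric spaces in the presence of bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
We prove that the damped Landau-Lifshitz flow from any closed surface into $\mathbb S^2$, or into any compact Hermitian symmetric space, converges to a single harmonic map as $t\to\infty$, away from finitely many fixed points and at a polynomial rate. The same holds for the harmonic map heat flow into any compact symmetric space. There is no assumption on the energy, on the limit or on the bubbles. The main step is a \L{}ojasiewicz-Simon inequality which is valid near every bubble tree. It also shows that the energies of harmonic maps into these targets form a discrete set, and that the map left behind at a finite singular time is continuous. The key observation is that, in a loop group gauge, the energy of a degenerating neck is an analytic function of its boundary values and of two scalar parameters, and that the tension field controls the derivatives in both parameters.

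\bigskip

\section{Introduction}
Let $M$ be a closed oriented Riemannian surface and let $N$ be a closed K\"ahler manifold with complex structure $J$. Given $\alpha>0$ and $\beta\in\R$, we consider the Landau-Lifshitz flow
\begin{equation}\label{LL}
\begin{cases}
u_t=\alpha\tau(u)-\beta J(u)\tau(u),\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $\tau(u)$ is the tension field of $u(t):M\to N$. The target $N=\mathbb S^2$ gives the basic model of ferromagnetism. For $\beta=0$ one obtains the harmonic map heat flow, and then $N$ need not be K\"ahler. With $e(u)=\frac12|\nabla u|^2$ and $E(u)=\int_Me(u)$, smooth solutions satisfy
\begin{equation}\label{energy}
\frac{d}{dt}E(u)=-\alpha\|\tau(u)\|_{L^2}^2,\qquad |u_t|^2=(\alpha^2+\beta^2)|\tau(u)|^2.
\end{equation}

We first recall the existence theory. Struwe \cite{St} constructed global weak solutions of the heat flow which are smooth except at finitely many points of space-time. The corresponding theory for (\ref{LL}) with $N=\mathbb S^2$ is due to Guo and Hong \cite{GH} and Harpes \cite{Hp}; see also Li and Zhao \cite{LZ0} and Chung and Han \cite{CH} for flows on $\R^2$. Along suitable sequences $t_n\to\infty$, the maps $u(t_n)$ split into a harmonic map from $M$, called the body map, and a tree of harmonic spheres. This is the work of Qing \cite{Q}, Ding and Tian \cite{DT}, Qing and Tian \cite{QT} and Lin and Wang \cite{LW}. For the heat flow from $\R^2$ to $\mathbb S^2$, Jendrej, Lawrie and Schlag \cite{JLS} obtained a bubble decomposition in continuous time, in which the harmonic maps may depend on time.

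These results leave open whether the flow converges, since the body map and the bubbling points could depend on the sequence $t_n$. Convergence is well understood when no bubble can form. For targets of nonpositive curvature it goes back to Eells and Sampson \cite{ES} and Hartman \cite{H}. Li and Zhao \cite{LZ}, whose work is the starting point of this paper, proved it for (\ref{LL}) from $\mathbb H^2$ to $\mathbb H^2$ by means of the caloric gauge. For real analytic targets, Simon \cite{Si} deduced it from the inequality
\begin{equation}\label{simon}
|E(u)-E(Q)|\le C\|\tau(u)\|_{L^2}^{\gamma},\qquad\gamma>1,
\end{equation}
which holds for $u$ in a strong neighborhood of a harmonic map $Q$.

Much less is known in the presence of bubbles. For the heat flow from $\mathbb S^2$ to $\mathbb S^2$, Topping proved convergence when the body map and the bubbles have the same orientation \cite{T1}, and later for mixed orientations under a nondegeneracy condition on the bubble tree \cite{T2}. In the same setting Waldron \cite{W1} proved (\ref{simon}) in general with $\gamma=1$, which does not suffice for convergence, and obtained $\gamma>1$ and convergence when the body map is nonconstant. For domains of positive genus, Rupflin \cite{R1}, following Malchiodi, Rupflin and Sharp \cite{MRS}, treated a single bubble attached to a constant map.

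Two other questions are tied to (\ref{simon}). One is the conjecture of Simon and Lin that the energies of harmonic maps into an analytic target form a discrete set; see \cite{L,R2}, and Valli \cite{V} for maps from $\mathbb S^2$ to unitary groups. The other is Topping's question \cite{T3} whether, for analytic targets, the map left behind at a finite singular time is continuous. Waldron \cite{W2} proved this for the heat flow into $\mathbb S^2$. Both convergence and continuity can fail for targets which are merely smooth \cite{T1,T3}.

In this paper we prove (\ref{simon}) near arbitrary bubble trees, for all closed domains and all compact symmetric targets. We cut $M$ into thick parts and long cylinders $[0,L]\times S^1$, and replace the map on each cylinder by a harmonic one. There are then two main obstacles. First, the energy of such a harmonic neck is not analytic in the gluing parameter $\lambda=e^{-L}$, because its expansion contains arbitrarily high powers of $L$. Second, even if this expansion converges as a function of two independent variables $\lambda$ and $L$, the curve $\lambda=e^{-L}$ is not analytic at $L=\infty$. A change of scale of the bubble only controls the derivative along this curve.

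We overcome the first obstacle by a gauge. A harmonic map into a compact Lie group gives a loop of flat connections (Uhlenbeck \cite{U}), which can be written in terms of a holomorphic potential (Dorfmeister, Pedit and Wu \cite{DPW}). On a neck the holomorphic frame has the Floquet form $x^DP$, where $e^{2\pi iD}$ is the holonomy around the neck. The length $L$ then enters only through the product $LD$, and the energy becomes an analytic function of the boundary values, $1/L$ and $\lambda L$. The tools here come from the theory of constant mean curvature surfaces. The Floquet form was used by Kilian, Rossman and Schmitt \cite{KRS}, nodes were opened by this method by Traizet \cite{Tr}, and the area was computed by boundary terms by Heller, Heller and Traizet \cite{HHT}.

The second obstacle is removed by topology. Every neck of a bubble tree bounds a disc. The curvature of the loop of connections is the tension field, and these connections are unitary. Hence $D$ is bounded by the tension, however many bubbles the disc contains. On the other hand, we show that the derivative of the neck energy in $L$, with $\lambda$ frozen, is $O(\|D\|^2+\lambda\|D\|)$. Together with the Pohozaev identity this controls both partial derivatives, and Simon's argument applies.

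Before stating the results we fix the class of targets.
\begin{definition}
A target $N$ is called admissible if it is a compact connected Riemannian symmetric space. When $\beta\ne0$ in (\ref{LL}), we also require it to be Hermitian symmetric.
\end{definition}

{\bf Remark 1.1} The sphere $\mathbb S^2$, the spaces $\mathbb{CP}^n$ and the complex Grassmannians are admissible for all $\beta$. All round spheres and all compact connected Lie groups with bi-invariant metrics are admissible for $\beta=0$.

\medskip
Our main result is the following. It applies to the global solutions of \cite{St,GH,Hp} with arbitrary initial data, since these are smooth after their last singular time.
\begin{theorem}\label{main}
Let $\alpha>0$, $\beta\in\R$, let $N$ be admissible, and let $u$ be a smooth solution of the equation in (\ref{LL}) on $[T_0,\infty)\times M$. Then there exist a harmonic map $Q_\infty:M\to N$, a finite and possibly empty set $\{x_1,\dots,x_k\}\subset M$, and numbers $m_i>0$, $c>0$ such that, as $t\to\infty$,
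\begin{align}
&\|d_N(u(t),Q_\infty)\|_{L^2}\le\int_t^\infty\|u_t\|_{L^2}\,dt'=O(t^{-c}),\label{m1}\\
&e(u(t))\dv\rightharpoonup e(Q_\infty)\dv+\sum_{i=1}^km_i\delta_{x_i},\label{m2}\\
&\sup_{x\in K}d_N(u(t,x),Q_\infty(x))=O(t^{-c})\quad\text{for every compact }K\subset M\setminus\{x_1,\dots,x_k\}.\label{m3}
\end{align}
\end{theorem}

It is a consequence of the following inequality, in which $u$ is not assumed to be close to any particular map.
\begin{theorem}\label{loj}
Let $N$ be a compact connected symmetric space and let $E_*\ge0$. There exist $\gamma\in(1,2)$ and $\varepsilon>0$ such that every smooth $u:M\to N$ with $|E(u)-E_*|<\varepsilon$ satisfies
$$
|E(u)-E_*|\le\|\tau(u)\|_{L^2}^\gamma .
$$
In particular, the energies of harmonic maps from $M$ to $N$ take only finitely many values in each bounded interval.
\end{theorem}

Theorem \ref{loj} also gives information at finite singular times. Here the domain may be $\mathbb H^2$ or $\R^2$.
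\begin{theorem}\label{cont}
Let $M$ be a complete surface, let $N$ be admissible, and let $u$ be a smooth solution of (\ref{LL}) on $[0,T)\times M$, $T<\infty$, with $\sup_tE(u(t))+\int_0^T\|\tau(u)\|^2_{L^2}dt<\infty$. Then the $L^2_{loc}$ limit $u(T)$ of $u(t)$ as $t\to T$ is continuous on all of $M$.
\end{theorem}

{\bf Remark 1.2} To our knowledge, Theorems \ref{main} and \ref{loj} are new even for the heat flow from $\mathbb S^2$ to $\mathbb S^2$. We do not claim that the individual rescaled bubbles converge. Our proof does not cover general analytic targets, nor the limit $t\to\infty$ on noncompact domains. On $\R^2$ convergence is in fact false, by Gustafson, Nakanishi and Tsai \cite{GNT}.

\medskip
The rest of the paper is arranged as follows. Section 2 collects the background. In Section 3 we construct the gauge and prove the analyticity of the neck energy. Theorem \ref{loj} is proved in Section 4, and Theorems \ref{main} and \ref{cont} in Section 5. The Appendix contains the proofs of two standard lemmas.

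\section{Preliminaries}
Sobolev norms of maps are taken with respect to an isometric embedding of the target into a Euclidean space. Analytic always means real analytic.

\subsection{Reduction to unitary groups}
Let $\A$ be a finite direct sum of complex matrix algebras, and let $\tr$ be a combination, with positive coefficients, of the traces of the summands. We give $\A$ the inner product $\langle a,b\rangle=\Re\tr(a^*b)$. Let $G\subset\A$ be the group of unitary elements with the induced metric, and let $\g$ be its Lie algebra. The next lemma is proved in the Appendix.

\begin{lemma}\label{cartan}
Every compact connected symmetric space has a totally geodesic isometric immersion into a group $G$ of this form.
\end{lemma}

Such an immersion preserves $e(u)$ and $|\tau(u)|$, so it suffices to prove Theorem \ref{loj} for $N=G$. We identify the tangent spaces of $G$ with $\g$ by left translation. Then
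\begin{equation}\label{tension}
\tau(u)={\rm div}(u^{-1}\nabla u),\qquad\Delta u=u\,\tau(u)+\nabla u\cdot u^{-1}\nabla u .
\end{equation}
Split $A=u^{-1}du=A'+A''$ into its $(1,0)$ and $(0,1)$ parts. For $|\zeta|=1$ define the $\g$-valued one-form
$$
A_\zeta[u]=\tfrac12(1-\zeta^{-1})A'+\tfrac12(1-\zeta)A''.
$$
Since $dA+A\wedge A=0$, its curvature is
\begin{equation}\label{curv}
dA_\zeta+A_\zeta\wedge A_\zeta=\tfrac14(\zeta-\zeta^{-1})\,d(A'-A''),\qquad|d(A'-A'')|=|\tau(u)|.
\end{equation}
We will use two elementary facts about unitary connections. By Duhamel's formula, the holonomies of two connections along a circle differ by at most a constant times the $L^1$ norm of their difference on that circle. Applying this in the radial gauge, we see that the holonomy around a disc differs from $1$ by at most a constant times the $L^1$ norm of the curvature on the disc.

\subsection{Bubble trees}
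We recall the compactness theorem for almost harmonic maps \cite{DT,QT,LW}, with the bubbles arranged in a tree as in Parker \cite{P}. Constant bubbles are allowed. Near each bubbling point of $M$ we fix a conformal coordinate.

\begin{lemma}\label{tree}
Let $N$ be closed, and let $u_n:M\to N$ be smooth maps with bounded energy and $\|\tau(u_n)\|_{L^2}\to0$. After passing to a subsequence, there are a finite tree with root $0$ and finite energy harmonic maps $\omega_i:M_i\to N$ indexed by its vertices, where $M_0=M$ and $M_i=\mathbb C$ for $i\ne0$, with the following properties. To each child $j$ of a vertex $i$ correspond points $q_j^n\to q_j^\infty$ in $M_i$ and positive numbers $\rho_j^n\to0$. Different children of $i$ have different points $q_j^\infty$. If we set $u_{n,0}=u_n$ and $u_{n,j}(z)=u_{n,i}(q_j^n+\rho_j^nz)$, then
\begin{enumerate}
\item[(i)] $u_{n,i}\to\omega_i$ in $H^2_{loc}$ on $M_i\setminus\{q_j^\infty: j\text{ is a child of }i\}$;
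\item[(ii)] $\displaystyle\lim_{R\to\infty}\limsup_{n\to\infty}\ {\rm osc}\{u_{n,i}(z):R\rho_j^n\le|z-q_j^n|\le R^{-1}\}=0$ for each child $j$ of $i$.
\end{enumerate}
Each $\omega_j$, $j\neq0$, extends smoothly to $\mathbb C\cup\{\infty\}$, and $\omega_j(\infty)=\omega_i(q_j^\infty)$.
\end{lemma}

\subsection{Local estimates}
If $u$ solves (\ref{LL}) and $w$ is a bounded Lipschitz weight, integration by parts gives
\begin{equation}\label{locen}
\frac d{dt}\int w\,e(u)=\int w_t\,e(u)-\alpha\int w|\tau(u)|^2-\int\langle u_t,\nabla w\cdot\nabla u\rangle .
\end{equation}
We also recall the small energy estimate \cite{DT}. There is $\varepsilon_0>0$ such that, if $r$ is small and the energy of a map $u$ in the ball $B_{2r}$ is at most $\varepsilon_0$, then
\begin{equation}\label{epsreg}
\|\nabla^2u\|_{L^2(B_r)}\lesssim r^{-1}\|\nabla u\|_{L^2(B_{2r})}+\|\tau(u)\|_{L^2(B_{2r})}.
\end{equation}

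\begin{lemma}\label{parreg}
Let $u$ be a smooth solution of (\ref{LL}) on $[t_0,t_0+r^2)\times B_{4r}$, with $r$ small. Suppose that its energy in $B_{4r}$ stays below $\varepsilon_0$ and that $\iint|\tau(u)|^2\le C_0$. Then $r\|\nabla^2u(t)\|_{L^2(B_{r/2})}\le C(C_0)$ for $t\ge t_0+r^2/2$.
\end{lemma}
\begin{proof}
Rescale to $r=1$. Let $\chi$ be a cutoff supported in $B_2$ and equal to $1$ on $B_1$, and set $y=\int\chi^2|\tau|^2$, $m=\int_{B_4}|\tau|^2$. By (\ref{epsreg}) and the Gagliardo-Nirenberg inequality, $\|\nabla u\|_{L^4(B_2)}^4\lesssim1+m$. The covariant derivative $\nabla_t\tau$ equals the covariant Laplacian of $u_t$ up to $O(|\nabla u|^2|u_t|)$. Since $J$ is parallel and skew,
$$
y'\le-\alpha\int\chi^2|\nabla\tau|^2+Cm+C\|\nabla u\|_{L^4(B_2)}^2\|\chi\tau\|_{L^4}^2\le Cm+C(1+m)y,
$$
where the last step uses the Gagliardo-Nirenberg and Kato inequalities. As $\int y\,dt\le\int m\,dt\le C_0$, Gronwall's inequality bounds $y$ on the second half of the interval. Now apply (\ref{epsreg}).
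\end{proof}

\subsection{The abstract \L{}ojasiewicz-Simon inequality}
We use Simon's theorem \cite{Si} in the following form. Its short proof is recalled in the Appendix.
\begin{lemma}\label{LS}
Let $X\subset Y\subset\mathcal H$ be continuous embeddings of real Banach spaces, with $\mathcal H$ a Hilbert space. Let $\F:X\to\R$ and $\G:X\to Y$ be analytic near $0$, with $d\F(x)[x']=\langle\G(x),x'\rangle_{\mathcal H}$. If $\G(0)=0$ and $d\G(0)$ is Fredholm of index zero, then there is $\gamma_0\in(1,2]$ such that $|\F(x)-\F(0)|\lesssim\|\G(x)\|_Y^{\gamma_0}$ near $0$.
\end{lemma}

\section{The loop group gauge}
Write $\zeta=e^{i\vartheta}$. For a Banach space $X$, let $\Lambda X$ be the space of loops $\Phi=\sum_{k\in\mathbb Z}\Phi_k\zeta^k$ with norm $\|\Phi\|_\Lambda=\sum\|\Phi_k\|_X$. Let $\Lambda^+X$ be the subspace of loops without negative powers, and let $\Lambda_2X$ be defined by the stronger norm $\sum2^{|k|}\|\Phi_k\|_X$. Adjoints of loops are taken pointwise on $|\zeta|=1$.

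The first two lemmas are local forms of the construction in \cite{DPW}.
\begin{lemma}\label{fact}
Let $X=\A$ or $X=H^{3/2}(S^1;\A)$. Every $\Phi\in\Lambda X$ near $1$ has a unique factorization $\Phi=FB$ with factors near $1$, such that $F$ is unitary, $F|_{\zeta=1}=1$ and $B\in\Lambda^+X$. The factors are analytic in $\Phi$. If $\Phi-1\in\zeta^{-1}\varphi+\Lambda^+X$, then $F|_{\zeta=-1}=1-2(\varphi-\varphi^*)$ to first order in $\Phi-1$.
\end{lemma}
\begin{proof}
The skew-Hermitian loops vanishing at $\zeta=1$ form a closed complement of $\Lambda^+X$ in the Banach algebra $\Lambda X$. The projection onto them is
$$
\Phi\mapsto\sum_{k<0}\big((\zeta^k-1)\Phi_k-(\zeta^{-k}-1)\Phi_k^*\big).
$$
Apply the inverse function theorem to $(S,B)\mapsto e^SB$, with $S$ in this complement.
\end{proof}

We always write $B=B_0(1+\zeta C+O(\zeta^2))$ in this section.

\begin{lemma}\label{dpw}
Let $\Phi$ be a holomorphic map from a planar domain to the invertible elements of $\Lambda\A$, such that $\eta=\Phi^{-1}d\Phi=\sum_{k\ge-1}\eta_k\zeta^k$. Suppose that $\Phi=\Psi B$ with smooth factors, where $\Psi$ is unitary, $\Psi|_{\zeta=1}=1$ and $B^{\pm1}\in\Lambda^+\A$. Then $v=\Psi|_{\zeta=-1}$ is harmonic, $\Psi^{-1}d\Psi=A_\zeta[v]$, and
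\begin{equation}\label{exact}
v^{-1}\partial v=-2B_0\eta_{-1}B_0^{-1},\qquad e(v)\dv=-4i\,d\tr(C\eta_{-1}).
\end{equation}
\end{lemma}
\begin{proof}
We have $\Psi^{-1}d\Psi=B\eta B^{-1}-dB\,B^{-1}$. Its $(1,0)$ part contains only powers $\zeta^k$ with $k\ge-1$, and its $(0,1)$ part only powers with $k\ge0$. It is skew-Hermitian and vanishes at $\zeta=1$. Hence it equals $\frac12(1-\zeta^{-1})A'+\frac12(1-\zeta)A''$ for some $A$, and $\zeta=-1$ gives $A=v^{-1}dv$. This connection is flat for all $\zeta$, so $v$ is harmonic by (\ref{curv}). The coefficients of $\zeta^{-1}$ and $\zeta$ give $A'=-2B_0\eta_{-1}B_0^{-1}$ and $A''=2B_0\,\bar\partial C\,B_0^{-1}$. Since $e(v)\dv=-i\tr(A'\wedge A'')$ and $\eta_{-1}$ is a holomorphic one-form, (\ref{exact}) follows.
\end{proof}

Next we introduce function spaces which are uniform as a neck degenerates. For $r\in\{\frac12,\frac32\}$, let $\B^r$ consist of the expressions
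$$
c+f(x)+g(y),
$$
where $c\in\A$, and $f,g$ are $\A$-valued holomorphic functions on the unit disc which vanish at $0$ and have boundary values in $H^r$. Let $\B_0^r$ be the subspace $c=0$. For $|\lambda|<\frac12$ we regard these expressions as functions on
$$
\{(x,y):\ xy=\lambda,\ |x|\le1,\ |y|\le1\}.
$$
This set is an annulus if $\lambda\ne0$, and a pair of discs with a common center if $\lambda=0$. The restrictions to the two boundary circles are
$$
c+f(x)+g(\lambda/x)\quad\text{on }|x|=1,\qquad c+f(\lambda/y)+g(y)\quad\text{on }|y|=1.
$$
They are bounded operators $\B^r\to H^r(S^1)$, analytic in $\lambda$. Conversely, $c$ and $f$ are the nonnegative Fourier modes of the first restriction, and $g$ is given by the positive modes of the second. It follows that pointwise multiplication is a bounded bilinear map $\B^{3/2}\times\B^r\to\B^r$ which is analytic in $\lambda$, including at $\lambda=0$. Finally, the operator
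$$
\Theta=x\partial_x-y\partial_y
$$
is an isomorphism $\B_0^{3/2}\to\B_0^{1/2}$. On the annulus it acts as $x\,d/dx$.

\begin{lemma}\label{floquet}
For all small $\varphi\in\B_0^{3/2}$, $a=a^*\in\A$ and $\lambda\in\R$, there exist $P\in1+\Lambda_2\B_0^{3/2}$ and $D,c\in\Lambda_2\A$, analytic in $(\varphi,a,\lambda)$, such that
\begin{equation}\label{ode}
\Theta P+DP=P\xi,\qquad\xi=\zeta^{-1}\Theta\varphi+c .
\end{equation}
Here $c$ contains no power below $\zeta^{-1}$, and
\begin{equation}\label{closing}
D=D^*,\qquad D|_{\zeta=\pm1}=0,\qquad\frac1\pi\int_0^{2\pi}D\sin\vartheta\,d\vartheta=a .
\end{equation}
To first order $P=1+\zeta^{-1}\varphi$, and $(P,D,c)=(1,0,0)$ when $(\varphi,a)=0$. When $\lambda=0$ we have $D=c=a\sin\vartheta$. In particular $D=a\sin\vartheta+\lambda\widetilde D$ with $\widetilde D$ analytic.
\end{lemma}
\begin{proof}
Let $W$ be the real space of loops satisfying (\ref{closing}) with $a=0$, and let $W'$ be the space of loops with no power below $\zeta^{-1}$. Then $\Lambda_2\A=W\oplus W'$. Indeed, the coefficients with $k\le-2$ of a Hermitian loop can be prescribed freely. They determine the loop up to $a_0+a_1\cos\vartheta+a_2\sin\vartheta$, and the last three conditions in (\ref{closing}) determine $a_0,a_1,a_2$.

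Write $P=1+P'$ and $D=a\sin\vartheta+D'$ with $D'\in W$. The linearization of (\ref{ode}) at the origin in the unknowns is
$$
(P',D',c)\mapsto\Theta P'+D'-c .
$$
This is an isomorphism from $\Lambda_2\B_0^{3/2}\times W\times W'$ onto $\Lambda_2\B^{1/2}$, so the implicit function theorem applies. When $\lambda=0$, evaluating (\ref{ode}) at $x=y=0$ gives $D=c$. Hence $D'\in W\cap W'=0$.
\end{proof}

Let $\mathcal C_L=[0,L]\times S^1$ be the flat cylinder with coordinates $(s,\theta)$. For a map $v$ on $\mathcal C_L$ put
$$
H(v;s)=\int_{S^1}\big(|v_s|^2-|v_\theta|^2\big)(s,\theta)\,d\theta .
$$
If $v$ is harmonic, this does not depend on $s$ and we write $H(v)$. Boundary values at $s=0$ and $s=L$ are denoted by $h=(h_0,h_1)\in H^{3/2}(S^1;G)^2$.

\begin{proposition}\label{neck}
On a neighborhood of $(h,\ell,\mu)=(1,0,0)$ in $H^{3/2}(S^1;G)^2\times\R^2$ there are analytic maps $\E$, $\V$, $D$, with values in $\R$, $H^{1/2}(S^1;\g)^2$, $\Lambda_2\A$ respectively, which have the following properties.
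\begin{enumerate}
\item[(i)] $d_h\E[h\phi]=\langle\V,\phi\rangle_{L^2(d\theta)}$, and $d_h\V(1,0,0)$ is the multiplier $|\partial_\theta|$ on each circle.
\item[(ii)] For $\ell>0$, regard $\E$ as a function of $h$ and of the independent variables
$$
L=1/\ell,\qquad\lambda=\ell\mu .
$$
Then
\begin{equation}\label{dL}
|\partial_L\E|\lesssim\|D\|_\Lambda\big(\|D\|_\Lambda+|\lambda|\big).
\end{equation}
\item[(iii)] If $\lambda=e^{-L}$, there is a harmonic map $v\in H^2(\mathcal C_L;G)$ with boundary values $h$, energy $\E$ and outward normal derivative $h\V$. It satisfies
\begin{equation}\label{total}
\partial_L\E-\lambda\partial_\lambda\E=-\tfrac12H(v).
\end{equation}
The holonomy of $A_\zeta[v]$ around $\mathcal C_L$ is unitarily conjugate to $e^{2\pi iD(\zeta)}$, and $D(\zeta)$ is small and Hermitian. Uniformly in $L$, we have $|v-1|\lesssim\|h-1\|_{H^{3/2}}$, the $L^6$ norm of $\nabla v$ on each segment of length one is bounded, and $|v_\theta|\lesssim\lambda^{1/3}$ for $L/3\le s\le2L/3$.
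\end{enumerate}
\end{proposition}
\begin{proof}
{\bf Step 1. Boundary quantities.} Let $(\varphi,a,\lambda)$ be as in Lemma \ref{floquet}, and let $p\in\g$ and $Z\in\Lambda\A$ be small. Parametrize the two boundary circles by $x=e^{i\theta}$ and $y=e^{-i\theta}$, and label them $0$ and $1$. By Lemma \ref{fact}, factor
$$
P=FB\quad\text{on circle }0,\qquad e^{-Z}P=FB\quad\text{on circle }1.
$$
Let $\xi_{-1}$ be the coefficient of $\zeta^{-1}$ in $\xi$, and put $U=B_0\xi_{-1}B_0^{-1}$. On circle $k\in\{0,1\}$ define
\begin{equation}\label{bdry}
h_k=e^pF|_{\zeta=-1},\qquad\V_k=2(-1)^{k+1}(U-U^*),\qquad I_k=4(-1)^k\,\Re\int_0^{2\pi}\tr(C\xi_{-1})\,d\theta .
\end{equation}
These are analytic functions of $(p,\varphi,a,\lambda,Z)$ with values in $H^{3/2}$, $H^{1/2}$ and $\R$.

{\bf Step 2. Definition of $\E$.} For small Hermitian $b$, substitute
\begin{equation}\label{subst}
a=\ell b,\qquad\lambda=\ell\mu,\qquad Z=b\sin\vartheta+\mu\widetilde D(\varphi,\ell b,\ell\mu).
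\end{equation}
This substitution is analytic, and $Z=LD$ when $\ell>0$. At $\ell=\mu=0$, Lemma \ref{fact} shows that the linearization of $(p,\varphi,b)\mapsto h$ at the origin is
$$
(p,\,f+g,\,b)\mapsto\big(p-2(f-f^*),\ p+2ib-2(g-g^*)\big).
$$
This is an isomorphism onto $H^{3/2}(S^1;\g)^2$. We can therefore solve for $(p,\varphi,b)$ as analytic functions of $(h,\ell,\mu)$, which vanish when $h=1$. This defines $\V$, $D$ and $\E=I_0+I_1$. When $\ell=\mu=0$ we have $\xi_{-1}=xf'(x)$ on circle $0$ and $\xi_{-1}=-yg'(y)$ on circle $1$. This gives $d_h\V(1,0,0)=|\partial_\theta|$.

{\bf Step 3. Proof of (iii).} Let $\lambda=e^{-L}$ and $x=e^{-s+i\theta}$. On the universal cover of $\mathcal C_L$, equation (\ref{ode}) says that $\Phi=x^DP$ satisfies $\Phi^{-1}d\Phi=\xi\,dx/x$. Since $\|sD\|_\Lambda\le\|Z\|_\Lambda$ is small, we may factor $e^{-sD}P=FB$ at every point of $\mathcal C_L$. Then
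$$
\Phi=\Psi B,\qquad\Psi=e^{i\theta D}F .
$$
By (\ref{closing}), $\Psi$ is unitary, $\Psi|_{\zeta=1}=1$, and $\Psi|_{\zeta=-1}=F|_{\zeta=-1}$ is periodic in $\theta$. Thus $v=e^pF|_{\zeta=-1}$ is a harmonic map on $\mathcal C_L$ by Lemma \ref{dpw}, and its holonomy is $F^{-1}e^{2\pi iD}F$. Formula (\ref{exact}) and Stokes' theorem identify its normal derivative and its energy with those given by (\ref{bdry}).

The map $v$ is an analytic function of $p$ and $e^{-sD}P$. The holomorphic function $P$ is bounded in $H^2$ on segments of length one, and $\|P_\theta\|_\Lambda\lesssim|x|+|y|\lesssim\lambda^{1/3}$ on the middle third. The stated bounds on $v$ follow. After the change of variable $s=Ls'$, the map $v$ is differentiable in $(h,L)$ with values in $H^1$, and its energy is $\frac12\iint(L^{-1}|v_{s'}|^2+L|v_\theta|^2)\,ds'd\theta$. Differentiate in $L$ with $h$ fixed. Since $v$ is harmonic, only the explicit factors contribute, and we obtain (\ref{total}).

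{\bf Step 4. Proof of (i).} By the first variation formula, the analytic function $d_h\E[h\phi]-\langle\V,\phi\rangle$ of $(\ell,\mu)$ vanishes on the curve $\mu=\ell^{-1}e^{-1/\ell}$, $\ell>0$. A nonzero analytic germ has the form $\mu^k\psi(\ell,\mu)$ with $\psi(\ell,0)\not\equiv0$. It cannot vanish on this curve, on which $\mu$ is positive and smaller than every power of $\ell$. Hence the identity holds for all small $(\ell,\mu)$.

{\bf Step 5. Proof of (ii).} Keep $(p,\varphi,a,\lambda)$ fixed and vary $L$. In (\ref{bdry}) only $Z=LD$ changes. Differentiating $\E=I_0+I_1$ and using (i), we get
$$
\partial_L\E=\mathcal Y[D],\qquad\mathcal Y:=d_ZI_1-\langle\V_1,h_1^{-1}d_Zh_1\rangle_{L^2}.
$$
Here $\mathcal Y$ is an analytic function of $(p,\varphi,a,\lambda,Z)$ with values in the real dual of $\Lambda\A$.

We claim that $\mathcal Y=0$ when $a=0$ and $\lambda=0$. In that case $D=c=0$. For every small $Z$, the function $\Phi=e^{-Z}P$ is then holomorphic on the whole disc $|y|<1$, with $\Phi^{-1}d\Phi=\zeta^{-1}dg$. Lemma \ref{dpw} yields a harmonic map on this disc with boundary value $h_1$, normal derivative $h_1\V_1$ and energy $I_1$. The first variation formula for this family of harmonic discs is exactly $\mathcal Y=0$.

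It follows that $\|\mathcal Y\|\lesssim|a|+|\lambda|$. Since $|a|\lesssim\|D\|_\Lambda$ by (\ref{closing}), we obtain (\ref{dL}).
\end{proof}

\section{The \L{}ojasiewicz inequality near a bubble tree}
In this section $u_n:M\to G$ are smooth maps with
\begin{equation}\label{seq}
E(u_n)\to E_*,\qquad\delta_n=\|\tau(u_n)\|_{L^2}\to0 .
\end{equation}
We pass to the subsequence of Lemma \ref{tree}. For a child $j$ of $i$, the $j$-th neck is the annulus $R\rho_j^n\le|z-q_j^n|\le R^{-1}$ in $M_i$. We identify it with $\mathcal C_{L}$ by
$$
R(z-q_j^n)=e^{-s+i\theta},\qquad e^{-L}=\lambda=R^2\rho_j^n .
$$
Thus $L=L_j^n\to\infty$. Let $\varepsilon_1>0$ be a small constant depending only on $G$. We fix $R$ so large that, for large $n$, the map $u_n$ is within $\varepsilon_1$ of $\omega_j(\infty)$ on the $j$-th neck, and its two boundary values are within $\varepsilon_1$ of $\omega_j(\infty)$ in $H^{3/2}(S^1)$. Implicit constants may depend on $R$ and on the sequence, but not on $n$. Those which multiply $\varepsilon_1$ depend only on $G$.

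\subsection{Estimates on one neck}
We drop the indices $n$ and $j$, and assume $\omega_j(\infty)=1$ after a left translation. Let $h$ be the boundary values of $u$ on $\mathcal C_L$, and let $v$ be the harmonic map of Proposition \ref{neck}(iii). All quantities of that proposition are evaluated at $(h,\ell,\mu)=(h,1/L,Le^{-L})$.

The circle $\{s\}\times S^1$ bounds a coordinate disc $\mathbb D_s\subset M$ of radius $O(e^{-s})$. By scaling, the tension $\tau_{\mathcal C}$ of $u$ in the metric of the cylinder satisfies
\begin{equation}\label{tcyl}
\|e^s\tau_{\mathcal C}\|_{L^2(\mathcal C_L)}\lesssim\delta .
\end{equation}

\begin{lemma}\label{replace}
The difference $w=u-v$ satisfies
\begin{align}
&\|\nabla w\|_{L^2(\mathcal C_L)}+\big\||\nabla v|\,w\big\|_{L^2(\mathcal C_L)}+\|w_s\|_{H^{1/2}(\partial\mathcal C_L)}\lesssim\delta,\label{r1}\\
&\Big|\int_{\mathcal C_L}e(u)-\E\Big|\lesssim\delta^2.\label{r2}
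\end{align}
\end{lemma}
\begin{proof}
Since $|v-1|\lesssim\varepsilon_1$, (\ref{tension}) gives $\Delta|v-1|^2\ge|\nabla v|^2$. Multiply by $|w|^2$, which vanishes on the boundary, and integrate by parts. This yields
\begin{equation}\label{hardy}
\big\||\nabla v|\,w\big\|_{L^2}\lesssim\varepsilon_1\|\nabla w\|_{L^2}.
\end{equation}
Subtracting the equations (\ref{tension}) for $u$ and $v$, we have
\begin{equation}\label{deltaw}
|\Delta w|\lesssim|\tau_{\mathcal C}|+(|\nabla u|+|\nabla v|)(|\nabla w|+|\nabla v||w|).
\end{equation}
Moreover $|w|\lesssim\varepsilon_1$, and $\|e^{-s}w\|_{L^2}\lesssim\|\nabla w\|_{L^2}$ because $w=0$ at $s=0$. Pairing $\Delta w$ with $w$ and using $|\nabla u|\le|\nabla v|+|\nabla w|$, (\ref{tcyl}) and (\ref{hardy}), we obtain
$$
\|\nabla w\|_{L^2}^2\lesssim\delta\|\nabla w\|_{L^2}+\varepsilon_1\|\nabla w\|_{L^2}^2 .
$$
This bounds the first two terms of (\ref{r1}).

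On the segments of length $3$ at the two ends of $\mathcal C_L$, both $\nabla u$ and $\nabla v$ are bounded in $L^6$, by Lemma \ref{tree}(i) and Proposition \ref{neck}(iii). So (\ref{deltaw}) gives $\|\Delta w\|_{L^{3/2}}\lesssim\delta$ there. Boundary elliptic estimates and Sobolev embedding give $\|w\|_{W^{1,6}}+\|w\|_{L^\infty}\lesssim\delta$ on the end segments of length $2$. Using (\ref{deltaw}) once more, we get $\|w\|_{H^2}\lesssim\delta$ on the end segments of length $1$. Taking traces completes (\ref{r1}).

Finally,
$$
\int e(u)-\int e(v)=\frac12\int|\nabla w|^2-\int\langle\Delta v,w\rangle .
$$
The vector $\Delta v$ is normal to $G$ and is $O(|\nabla v|^2)$, while the normal component of $w$ is $O(|w|^2)$. Thus (\ref{r2}) follows from (\ref{r1}).
\end{proof}

The next lemma is the central estimate. Put $\delta'=\delta\log(1/\delta)$, with $\delta'=0$ if $\delta=0$.
\begin{lemma}\label{param}
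In the variables $(\kappa,\nu)$ defined by $\ell=\kappa^2$ and $\mu=\nu^3$, we have
$$
|\partial_\kappa\E|+|\partial_\nu\E|\lesssim\delta' .
$$
\end{lemma}
\begin{proof}
{\bf Step 1. The Pohozaev identity.} In a conformal coordinate $z$ centered in $\mathbb D_s$, pair the tension with $z\cdot\nabla u$ and integrate over $\mathbb D_s$. This gives
$$
|H(u;s)|\lesssim\int_{\mathbb D_s}|\tau(u)|\,|z|\,|\nabla u|\lesssim e^{-s}\delta .
$$
On the middle third of the neck, $\int_{S^1}|\nabla v|^2d\theta\lesssim|H(v)|+\lambda^{2/3}$. Average $H(v)-H(u;s)$ over $L/3\le s\le2L/3$ and use (\ref{r1}). We find
$$
|H(v)|\lesssim\lambda^{1/3}\delta+\big(|H(v)|^{1/2}+\lambda^{1/3}\big)\delta L^{-1/2}+\delta^2L^{-1}.
$$
By Young's inequality and (\ref{total}),
\begin{equation}\label{p1}
|\partial_L\E-\lambda\partial_\lambda\E|\lesssim\lambda^{1/3}\delta+\delta^2L^{-1}.
\end{equation}

{\bf Step 2. The holonomy.} By (\ref{curv}), the holonomy of $A_\zeta[u]$ around $\partial\mathbb D_s$ is $1+O(\delta)$ for all $|\zeta|=1$. By (\ref{r1}), there is $s\in(0,1)$ such that $u^{-1}\nabla u-v^{-1}\nabla v$ is $O(\delta)$ in $L^1(\{s\}\times S^1)$. So the holonomy of $A_\zeta[v]$ is also $1+O(\delta)$, and hence $\sup_{|\zeta|=1}|D(\zeta)|\lesssim\delta$. Since $D$ is bounded in $\Lambda_2\A$, its $k$-th Fourier coefficient is $O(\min(\delta,2^{-|k|}))$. Thus $\|D\|_\Lambda\lesssim\delta'$, and (\ref{dL}) gives
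\begin{equation}\label{p2}
|\partial_L\E|\lesssim\delta'^2+\lambda\delta' .
\end{equation}

{\bf Step 3. Conclusion.} The derivatives of $\E$ in $\ell=1/L$ and $\mu=\lambda L$ are bounded. Hence
\begin{equation}\label{p3}
|\lambda\partial_\lambda\E|\lesssim\lambda L,\qquad|\partial_L\E|\lesssim L^{-2}+\lambda\lesssim L^{-2}.
\end{equation}
We combine (\ref{p1})--(\ref{p3}) and bound a minimum by the geometric mean:
$$
|\lambda\partial_\lambda\E|\lesssim\lambda^{1/3}\delta'+\min(\delta'^2,\lambda L)\lesssim\lambda^{1/3}\delta' .
$$
Inserting this into (\ref{p1}) and using (\ref{p3}) again,
$$
|\partial_L\E|\lesssim\lambda^{1/3}\delta'+\min(\delta^2L^{-1},L^{-2})\lesssim L^{-3/2}\delta' .
$$
Since $L=\kappa^{-2}$ and $\lambda=\kappa^2\nu^3$, we have
$$
\partial_\nu=3(\lambda L)^{-1/3}\lambda\partial_\lambda,\qquad\partial_\kappa=2L^{1/2}\lambda\partial_\lambda-2L^{3/2}\partial_L ,
$$
and the lemma follows.
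\end{proof}

\subsection{The proof of Theorem \ref{loj}}
\begin{proposition}\label{subseq}
Every sequence satisfying (\ref{seq}) has a subsequence along which
$$
|E(u_n)-E_*|\lesssim(\delta_n')^{\gamma_0}
$$
for some $\gamma_0\in(1,2]$.
\end{proposition}
\begin{proof}
{\bf Step 1. An analytic functional.} Let $K_0$ be $M$ with the discs $|z-q_j^\infty|<1/R$ of the children of the root removed. For $i\ne0$, let $K_i$ be the disc $|z|\le R$ with the corresponding discs of the children of $i$ removed. Let $K$ be the disjoint union of the $K_i$, with a fixed smooth area form, and let $\omega:K\to G$ equal $\omega_i$ on $K_i$. The boundary of $K$ consists of two circles for each neck, parametrized by $\theta$. Near them, $\partial_{\bf n}$ denotes the derivative $\pm\partial_s$ pointing out of $K$.

Choose cutoffs $\chi_j$ with disjoint supports, each equal to $1$ near the $j$-th removed disc and to $0$ near all the other boundary circles. For $q=(q_j)$ near $q^\infty$, the diffeomorphism
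$$
T_q(z)=z+\sum_j\chi_j(z)(q_j-q_j^\infty)
$$
moves the centers of the removed discs to the points $q_j$. For $U:K\to G$, let $E_q(U)$ be the energy of $U\circ T_q^{-1}$ on $T_q(K)$. By conformal invariance, the coefficients of $E_q$ are rational functions of the Jacobian matrix of $T_q$. They are therefore analytic in $q$ with values in $C^2$, and they do not depend on $q$ near $\partial K$.

For small $\phi\in H^2(K;\g)$ put $U=\omega e^\phi$. Let $h^j$ be the pair of boundary values of $\omega_j(\infty)^{-1}U$ on the two circles of the $j$-th neck. Define
$$
\F(\phi,q,\kappa,\nu)=E_q(U)+\sum_j\E(h^j,\kappa_j^2,\nu_j^3).
$$
We take $(0,q^\infty,0,0)$ as the origin. Let $d$ be the number of real parameters in $(q,\kappa,\nu)$, and set
\begin{gather*}
X=H^2(K)\times\R^d,\qquad Y=L^2(K)\times H^{1/2}(\partial K)\times\R^d,\\
\mathcal H=L^2(K)\times L^2(\partial K)\times\R^d,
\end{gather*}
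where $X$ is embedded by $\phi\mapsto(\phi,\phi|_{\partial K})$. Then $\F$ is analytic near the origin of $X$. By Proposition \ref{neck}(i), the $\phi$-component of its gradient $\G$ is
\begin{equation}\label{grad}
\Gamma(\phi)^*\big(-\tau_q(U),\ U^{-1}\partial_{\bf n}U+\V\big),\qquad\Gamma(\phi)=\int_0^1e^{-r\,{\rm ad}\,\phi}\,dr .
\end{equation}
Here $\tau_q$ is the tension associated with $E_q$, and $\V$ is taken from the adjacent neck. Thus $\G:X\to Y$ is analytic.

{\bf Step 2. The Fredholm property.} The finitely many parameters do not affect the index. Modulo compact operators, the derivative of (\ref{grad}) in $\phi$ at the origin is
$$
\phi\mapsto\big(-\Delta\phi,\ \partial_{\bf n}\phi+S(\phi|_{\partial K})\big),\qquad\big\|S-|\partial_\theta|\big\|_{H^{3/2}\to H^{1/2}}\lesssim\varepsilon_1,
$$
again by Proposition \ref{neck}(i). If there is no neck, this is the Laplacian of $M$. Otherwise we solve the Dirichlet problem and reduce to the boundary. Near each boundary circle $K$ is conformal to a flat cylinder, so its Dirichlet-to-Neumann operator is $|\partial_\theta|$ plus a compact operator. The reduced operator $H^{3/2}\to H^{1/2}$ is therefore $1+2|\partial_\theta|+O(\varepsilon_1)$ plus a compact operator. For small $\varepsilon_1$ it is Fredholm of index zero, and so is $d\G(0)$.

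{\bf Step 3. Evaluation along the sequence.} Define $x_n=(\phi_n,q^n,\kappa^n,\nu^n)$ by
$$
\omega e^{\phi_n}=u_{n,i}\circ T_{q^n}\ \text{ on }K_i,\qquad\kappa_j^n=(L_j^n)^{-1/2},\qquad\nu_j^n=\big(L_j^ne^{-L_j^n}\big)^{1/3}.
$$
By Lemma \ref{tree}(i), $x_n$ tends to the origin of $X$. The necks and the rescaled sets $T_{q^n}(K_i)$ partition $M$. Hence (\ref{r2}) gives
\begin{equation}\label{FE}
|\F(x_n)-E(u_n)|\lesssim\delta_n^2 .
\end{equation}
We claim that
\begin{equation}\label{Gn}
\|\G(x_n)\|_Y\lesssim\delta_n' .
\end{equation}
The interior part of (\ref{grad}) is $O(\delta_n)$ in $L^2$, because magnifying a small disc decreases the $L^2$ norm of the tension. The boundary part is $\pm\Gamma(\phi_n)^*h^{-1}w_s$, which is $O(\delta_n)$ in $H^{1/2}$ by (\ref{r1}). The derivatives in $\kappa_j$ and $\nu_j$ are bounded by Lemma \ref{param}.

It remains to treat $\partial_{q_j}\F=\partial_{q_j}E_q$. This is the variation of the energy of $u_{n,i}$ on $T_{q^n}(K_i)$ under a bounded vector field, which is constant near the $j$-th removed disc and vanishes near the other boundary circles. Extend the field as a constant over that disc, where it does not change the energy. Scaling back, we obtain a vector field $V$ on $M$ with $\|V\|_{L^\infty}\lesssim1$ such that
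$$
|\partial_{q_j}\F(x_n)|\lesssim\int_M|\tau(u_n)|\,|V|\,|\nabla u_n|\lesssim\delta_n .
$$
This proves (\ref{Gn}).

Letting $n\to\infty$ in (\ref{FE}) and (\ref{Gn}) gives $\F(0)=E_*$ and $\G(0)=0$. The proposition now follows from Lemma \ref{LS}, (\ref{FE}) and (\ref{Gn}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{loj}]
By Lemma \ref{cartan} we may take $N=G$. If the theorem fails, there are smooth maps $u_n$ with
$$
\delta_n^{1+1/n}<|E(u_n)-E_*|<1/n .
$$
They satisfy (\ref{seq}), and the first inequality contradicts Proposition \ref{subseq}. For the last assertion, note that a harmonic map with $|E(u)-E_*|<\varepsilon$ must have $E(u)=E_*$. So no $E_*\ge0$ is an accumulation point of the set of energies of harmonic maps.
\end{proof}

\section{Convergence to a harmonic map}
\subsection{The proof of Theorem \ref{main}}
Let $E_*=\lim_{t\to\infty}E(u(t))$, and put $y(t)=E(u(t))-E_*$ and $\delta(t)=\|\tau(u(t))\|_{L^2}$. If $y$ vanishes at some time, then $u$ is stationary afterwards and there is nothing to prove. Otherwise Theorem \ref{loj} gives $\delta\ge y^{1/\gamma}>0$ for large $t$. By (\ref{energy}),
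$$
y'\le-\alpha y^{2/\gamma},\qquad-\frac d{dt}\,y^{1-1/\gamma}\ge\alpha\Big(1-\frac1\gamma\Big)\delta .
$$
The first inequality gives $y\lesssim t^{-\gamma/(2-\gamma)}$, and then the second gives
\begin{equation}\label{length}
\int_t^\infty\delta\,dt'\lesssim t^{-\frac{\gamma-1}{2-\gamma}} .
\end{equation}
Since $\|u_t\|_{L^2}$ is a constant multiple of $\delta$, the maps $u(t)$ converge in $L^2$ to some $Q_\infty$, and (\ref{m1}) holds.

For $w\in C^1(M)$, (\ref{locen}) shows that $|\frac d{dt}\int w\,e(u)|\lesssim\delta^2+\delta$, which is integrable in time. Hence $e(u(t))\dv$ converges weakly to a measure as $t\to\infty$. To identify it, choose $t_n\to\infty$ with $\delta(t_n)\to0$ and apply Lemma \ref{tree}. The body map must be $Q_\infty$, so $Q_\infty$ is smooth and harmonic. Along a subsequence the convergence is strong in $H^1$ away from finitely many points. This proves (\ref{m2}).

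By (\ref{m2}), each point other than $x_1,\dots,x_k$ is the center of a small ball in which the energy of $u(t)$ is below $\varepsilon_0$ for all large $t$. Lemma \ref{parreg} bounds $u(t)$ in $H^2$ on a smaller ball, uniformly for large $t$. Interpolation with (\ref{m1}) gives (\ref{m3}), after halving $c$. \qed

\subsection{The proof of Theorem \ref{cont}}
The idea of deducing continuity from a \L{}ojasiewicz inequality for a weighted energy is due to Waldron \cite{W2}, who uses Struwe's monotonicity formula for the heat flow. We use a rational weight, which works for all $\beta$.

Fix $x_0\in M$, and let $d$ be the distance to $x_0$. For a large constant $C_1$, set
$$
r=\sqrt{C_1(T-t)},\qquad\sigma=-\log r,\qquad\rho=\frac{r^2}{r^2+d^2},
$$
and
$$
\Omega=\int\rho\,e(u),\qquad\eta^2=r^2\int\rho|\tau(u)|^2+\int\rho(1-\rho)\,e(u).
$$
On noncompact $M$, identity (\ref{locen}) is justified by a cutoff and our hypothesis.

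{\bf Step 1. Monotonicity.} We have $\rho_t=-C_1r^{-2}\rho(1-\rho)$ and $|\nabla\rho|^2/\rho\le4r^{-2}\rho(1-\rho)$. So (\ref{locen}) and Young's inequality give, for $C_1$ large and some $c>0$,
\begin{equation}\label{mono}
\frac{d\Omega}{d\sigma}\le-c\,\eta^2 .
\end{equation}
Let $\Omega_*$ be the limit of $\Omega$ as $\sigma\to\infty$.

{\bf Step 2. Summability.} We claim that there is $\gamma\in(1,2)$ such that, for large $\sigma$,
\begin{equation}\label{wloj}
\Omega-\Omega_*\lesssim\eta^\gamma .
\end{equation}
We may assume that $\eta$ is small. Take a conformal coordinate centered at $x_0$ with $|z|/d\to1$ at $x_0$, and consider $u(t,rz)$. On $\{1/2\le|z|\le4\}$, its gradient and tension are $O(\eta)$ in $L^2$. By (\ref{epsreg}), it is within $O(\eta)$ of a constant in $H^2(\{1\le|z|\le2\})$. Cut it off on this annulus in a normal chart of $N$, and extend it by that constant. We obtain a smooth map $\widetilde u:\mathbb S^2\to N$ with
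$$
\|\tau(\widetilde u)\|_{L^2}\lesssim\eta,\qquad|E(\widetilde u)-\Omega|\lesssim\eta^2 .
$$
The second bound uses $1-\rho\lesssim\rho(1-\rho)$ for $d\lesssim r$, and $\rho\lesssim\rho(1-\rho)$ for $d\gtrsim r$. Theorem \ref{loj} on $\mathbb S^2$, with $E_*=\Omega_*$, gives (\ref{wloj}).

By (\ref{mono}) and (\ref{wloj}), $\Omega-\Omega_*\lesssim\sigma^{-\gamma/(2-\gamma)}$. Put $\eta_k^2=\int_k^{k+1}\eta^2d\sigma$. Then $\sum_{k\ge m}\eta_k^2\lesssim m^{-\gamma/(2-\gamma)}$. Since $\gamma/(2-\gamma)>1$, the Cauchy-Schwarz inequality on dyadic blocks gives
\begin{equation}\label{sum}
\sum_k\eta_k<\infty .
\end{equation}

{\bf Step 3. Propagation up to time $T$.} Let $r_k=e^{-k}$, and define
$$
w=\frac{r_k^2d^4}{(r_k^2+d^2)^3},\qquad W(t)=\int w\,e(u).
$$
Choose $\sigma\in[k,k+1]$ with $\eta\le\eta_k$. At this time $w\lesssim\rho(1-\rho)$, so $W\lesssim\eta_k^2$. For $r\le r_k$, considering separately the cases $d^2\ge rr_k$ and $d^2\le rr_k$, we find
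$$
\frac{|\nabla w|^2}{w}\lesssim\frac w{d^2}\lesssim\frac w{rr_k}+\frac{\rho(1-\rho)}{r_k^2}.
$$
By (\ref{locen}), $W'\le C(rr_k)^{-1}W+Cr_k^{-2}\eta^2$. We have $dt=2C_1^{-1}r^2d\sigma$, so $\int_{r\le r_k}(rr_k)^{-1}dt\lesssim1$. Gronwall's inequality therefore yields
$$
W(t)\lesssim\epsilon_k^2:=\sum_{j\ge k}e^{-2(j-k)}\eta_j^2\qquad\text{whenever }\sigma(t)\ge k+1 .
$$
By (\ref{sum}), $\sum\epsilon_k<\infty$.

It follows that $u(T)$ has energy $O(\epsilon_k^2)$ on $\{r_k/10\le d\le10r_k\}$. By the Poincar\'e inequality, its mean values on the overlapping annuli $\{r_k/5\le d\le5r_k\}$ form a Cauchy sequence. By Lemma \ref{parreg}, $u(T)$ is bounded in $H^2$ on these annuli after rescaling them to unit size. By interpolation, its oscillation on them tends to zero. Thus $u(T)$ has a limit at $x_0$. Since $x_0$ was arbitrary, $u(T)$ is continuous. \qed

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{cartan}]
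Let $G_0$ be the identity component of the isometry group of $N$, and let $\varsigma$ be conjugation by the geodesic symmetry at a point $o$. The Cartan map $g\cdot o\mapsto g\,\varsigma(g)^{-1}$ is a totally geodesic immersion of $N$ into $G_0$. The universal cover of $N$ is the product of a flat factor and of irreducible factors whose metrics are multiples of their Killing forms. Hence $G_0$ has a bi-invariant metric for which the Cartan map is isometric.

On each simple ideal of the Lie algebra of $G_0$, this metric is a positive multiple of the Hilbert-Schmidt form of the adjoint representation on that ideal. On the center it is a positive definite form. The differentials of the characters of $G_0$ form a full lattice in the dual of the center, and every positive definite form is a positive combination of squares of vectors of such a lattice. Taking the corresponding unitary representations and weights, we obtain a homomorphism $G_0\to G$ which is an isometric immersion. It is totally geodesic, because geodesics are translates of one-parameter subgroups.
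\end{proof}

\begin{proof}[Proof of Lemma \ref{LS}]
Let $\Pi$ be the $\mathcal H$-orthogonal projection onto the finite-dimensional space $X_0=\ker d\G(0)$. Since $d\G(0)$ is symmetric, $d\G(0)+\Pi$ is injective, and hence invertible. Let $\Xi$ be the local analytic inverse of $\G+\Pi$, and let $f=\F\circ\Xi|_{X_0}$.

For small $x$ put $x'=\Xi(\Pi x)$. Since $x=\Xi(\G(x)+\Pi x)$, we have $\|x-x'\|_X\lesssim\|\G(x)\|_Y$. So $\G$ is $O(\|\G(x)\|_Y)$ on the segment from $x$ to $x'$. It follows that
$$
|\F(x)-f(\Pi x)|\lesssim\|\G(x)\|_Y^2,\qquad|\nabla f(\Pi x)|\lesssim\|\G(x')\|_Y\lesssim\|\G(x)\|_Y .
$$
The lemma now follows from \L{}ojasiewicz's inequality \cite{Lo}, which states that an analytic function $f$ near $0\in\R^m$ satisfies $|f-f(0)|\lesssim|\nabla f|^{\gamma_0}$ near $0$ for some $\gamma_0\in(1,2]$.
\end{proof}

\end{document}
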